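\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\wt}{\operatorname{wt}}

\title{Tracy-Widom Universality of Directed First and Last Passage Percolation in a Cone of Directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that directed first and last passage times across an $N\times k$ rectangle have GUE Tracy-Widom fluctuations whenever $k\to\infty$ and $k\le cN$, for every non-degenerate weight distribution with more than five moments. The constant $c>0$ depends on the distribution. With four moments we obtain the range $k\le N^\alpha$, $\alpha<\frac34$. The proof shows that the directed landscape is stable under renormalization.
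\end{abstract}
\maketitle

\section{Introduction}

The Tracy-Widom distribution of random matrix theory is expected to govern a wide class of planar growth models, much as the Gaussian governs sums. For directed lattice percolation this has been verified for a few special weight distributions by exact formulas, and for general distributions only in very thin rectangles. The following GUE central limit theorem holds in rectangles of fixed aspect ratio.

\begin{theorem}\label{main}
Let $X_i^j$ be independent and identically distributed, with mean $0$, variance $1$ and $\EE|X_i^j|^p<\infty$. Put
\[
L(N,k)=\sup_{0=i_0\le\dots\le i_k=N}\ \sum_{j=1}^k\sum_{i=i_{j-1}+1}^{i_j}X_i^j ,
\]
and let $R(N,k)$ be the corresponding infimum.

(a) If $p>5$, there are $\ell_0$ and functions $\mu(\ell)$, $\sigma(\ell)>0$ on $[\ell_0,\infty)$, depending on the law of $X_i^j$, such that
\[
\Bigl(\frac{L(N,k)}{N^{1/2}}-\mu(N/k)\sqrt k\Bigr)\frac{k^{1/6}}{\sigma(N/k)}\Longrightarrow F_{GUE}
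\qquad\text{whenever } k\to\infty,\ k\le N/\ell_0 .
\]
Moreover $\mu(\ell)\to2$ and $\sigma(\ell)\to1$ as $\ell\to\infty$.

(b) If $2<p\le5$, $k\to\infty$ and $k\le N^\alpha$ with $\alpha<\frac{3(p-2)}{p+4}$, there are constants $\mu_{N,k}\to2$ such that
\[
\Bigl(\frac{L(N,k)}{N^{1/2}}-\mu_{N,k}\sqrt k\Bigr)k^{1/6}\Longrightarrow F_{GUE}.
\]
The same statements hold for $-R(N,k)$, with its own constants.
\end{theorem}

Here $F_{GUE}$ is the limit law of $k^{1/6}(\xi_{\max}(k)-2\sqrt k)$, where $\xi_{\max}(k)$ is the top eigenvalue of a $k\times k$ GUE matrix \cite{TW}.

The theorem has a counterpart for site percolation. Let $L^l(N,k)$ and $L^f(N,k)$ be the largest and the smallest value of $\sum_{(i,j)\in\pi}X_i^j$ over up/right paths $\pi$ from $(1,1)$ to $(N,k)$.

\begin{corollary}\label{site}
Let the $X_i^j$ have mean $m$, variance $v^2>0$ and a finite $p$th moment. Then (a) and (b) hold with $L(N,k)$ replaced by $(L^l(N,k)-m(N+k-1))/v$ or by $(m(N+k-1)-L^f(N,k))/v$, each with its own constants.
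\end{corollary}

Johansson \cite{J} proved the Tracy-Widom law for geometric and exponential weights. For general weights, Baik and Suidan \cite{BS} obtained it for $k=o(N^\alpha)$, $\alpha<\frac3{14}$, assuming four moments, and for $\alpha<\frac37$ in the Gaussian case. Bodineau and Martin \cite{BM} independently obtained the range $\alpha<\frac67(\frac12-\frac1p)$. Suidan \cite{Su} gave a proof by Lindeberg's method. Auffinger, Baik and Corwin \cite{ABC} treated polymers, and McKeown and Zhang \cite{MZ} proved convergence to the directed landscape near the axis. These arguments compare the model directly with a solvable one, and to our knowledge $\frac37$ has not been passed for general weights. Theorem~\ref{main} replaces $\frac3{14}$ by $\frac34$ when $p=4$. It gives every $\alpha<1$ when $p=5$, and a full cone when $p>5$.

Both the centering and the cone have to depend on the distribution. Before normalization, Bernoulli($s$) weights give $L(N,k)\approx sN+2\sqrt{s(1-s)Nk}-sk$ for small $k/N$ \cite{Se}. The last term exceeds the fluctuations once $k\gg N^{3/7}$. If instead $k/N$ tends to a limit larger than $(1-s)/s$, a greedy path shows that $L(N,k)=N$ with high probability. So no single $\ell_0$ serves all distributions.

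We prove nothing about directions outside the cone, where universality for continuous weights remains open, and we do not compute $\mu$ or $\sigma$. The exponent in (b) is the one at which the largest of the $Nk^{2/3}$ weights near the optimal path reaches the size $N^{1/2}k^{-1/6}$ of the fluctuations. We therefore expect it to be sharp, in agreement with the fifth moment threshold predicted in \cite{BBP}, but we do not prove this.

The proof is by renormalization. When $N/k$ is large, a slab of boundedly many rows is close to Brownian last passage percolation, and hence to the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. We show that stacking slabs brings the model closer to the landscape, provided that four parameters are readjusted. To first order, the error made in one slab is felt only where the optimal path crosses it. There the passage times from the two ends look like Brownian motions kept apart by a wall, and a Taylor expansion of the killed heat kernel shows that only four moments of the error survive.

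\medskip
\noindent{\bf Note.} The picture of the limit as a renormalization fixed point is due to Corwin, Quastel and Remenik \cite{CQR}. Exchanging one time slab at a time is the starting point of Dauvergne and Zhang's characterization of the landscape \cite{DZ}. Our resampling arguments rest on the Brownian Gibbs property of Corwin and Hammond \cite{CH}, combined with a representation of the Airy sheet in the manner of Sarkar and Vir\'ag \cite{SV}.

\section{Proofs}

\subsection{The renormalization step}

A \emph{kernel} is a function $S:\RR^2\to[-\infty,\infty)$. Write
\[
(S*S')(x,y)=\sup_z\,[S(x,z)+S'(z,y)],\qquad \langle h|S|g\rangle=\sup_{x,y}\,[h(x)+S(x,y)+g(y)],
\]
and define the \emph{profiles} $h*S$ and $S*g$ similarly. \emph{Data on $I$} are functions which are bounded above, equal to $-\infty$ off $I$, and finite somewhere. To restrict a function to $I$ is to set it to $-\infty$ off $I$. A \emph{path} through a product of kernels is a choice of endpoints and intermediate points. For random kernels put
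\[
d_W(S,S')=\sup\bigl|\EE\phi(\langle h|S|g\rangle)-\EE\phi(\langle h|S'|g\rangle)\bigr| ,
\]
over $1$-Lipschitz $\phi$ with $|\phi|\le1$ and data $h,g$ on a common interval of length $W$. This bounds the $L^1$ distance between the two distribution functions on any unit interval.

A \emph{model} is a family of random kernels $S_{s,t}$, the \emph{slabs} of height $t-s$, with times in $\RR$ or in a lattice, such that:
\begin{itemize}
\item $S_{s,t}*S_{t,u}=S_{s,u}$, and disjoint slabs are independent;
\item $S_{s,s+t}$ has the law of a translate $S_t(\cdot+z,\cdot+z)$ of $S_t:=S_{0,t}$;
\item the laws are invariant under translation by some $q\in[1,2]$.
\end{itemize}
To work \emph{in units of height $\rho$} is to divide time, space and weight by $\rho$, $\rho^{2/3}$ and $\rho^{1/3}$. The directed landscape $\cL$ is a model whose law is invariant under changes of units, translations, reflection and transposition. The kernel $\cS=\cL_1$ is the Airy sheet, and $\cS(x,y)+(x-y)^2$ has law $F_{GUE}$ \cite{DOV}. For $\lambda\in\RR^4$ let
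\[
\cL^\lambda_t(x,y)=(1+\lambda_1)\cL_{(1+\lambda_2)t}(x,y)+\lambda_3t+\lambda_4(y-x).
\]

The letters $C,c$ denote positive absolute constants which change from line to line. For small $\delta$ put
\[
M=\delta^{-\gamma},\qquad W=\delta^{-\omega},\qquad K=\delta^{-\kappa}.
\]
Here $\kappa$, $\omega/\kappa$ and $\gamma/\omega$ are small enough that $K^C\le\delta^{-c}$, $W^C\le K^c$ and $M^C\le W^c$ for the finitely many $C,c$ that occur. Quantities of size at most $K^C\delta^4$ are \emph{negligible}. Let $P_V(z)=z^2$ for $|z|\le V$, and $P_V(z)=2V|z|-V^2$ otherwise.

A slab is \emph{admissible} if, in units of its own height, each of its translates has the following properties.
\begin{itemize}
\item[(A1)] With probability $1-\delta^4$, we have $S(x,y)\le M+\delta|x|-P_W(y-x)$ for all $x,y$, and $S(x,y)\ge-M-\delta|x|-(y-x)^2$ for $|y-x|\le W$.
\item[(A2)] For intervals $I\subset[-1/\delta,1/\delta]$ at mutual distances at least $M^2$, the restrictions of $S$ to the squares $I\times I$ agree with independent kernels with probability $1-\delta^4$.
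\end{itemize}
A model is \emph{$\delta_1$-good} if, for every power of two $\rho\in[K^{-C_0},W]$, its slabs of height $\rho$ are admissible and
\[
d_W(S_\rho,\cL_\rho)\le\delta_1\max(1,\rho^{-1/100})\quad\text{in units of height }\rho .
\]
The absolute constant $C_0$ is chosen in Section~\ref{s:step}.

\begin{proposition}\label{step}
If $\delta$ is small and $S$ is $W\delta$-good, there is $\lambda$ with $|\lambda|\le W^C\delta$ such that, for all integers $n\in[W^{11},K]$,
\[
d_{W^3}(S_n,\cL^\lambda_n)\le W^C\delta\,n^{-1/50}\quad\text{in units of height }n .
\]
\end{proposition}

Sections \ref{s:airy}--\ref{s:step} prove this proposition. Sections \ref{s:tails} and \ref{s:end} apply it.

\subsection{Estimates for the Airy sheet}\label{s:airy}

In this subsection $Q$ is large. Data and spatial arguments lie in a window of length $O(Q)$, and times lie in a fixed compact subset of $(0,\infty)$. Small parameters are bounded below by an arbitrary fixed power of $1/Q$. We discard without comment events whose probability decays faster than every power of $Q$. Brownian motions and bridges have variance $2$. Let $\cA_1>\cA_2>\cdots$ be the parabolic Airy line ensemble. We use four known facts.

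\smallskip
(F1) \emph{Regularity} \cite[Prop.~10.5, Cor.~10.7]{DOV}, \cite{DV1}. For all $x,y$ we have $|\cL_t(x,y)+(x-y)^2/t|\le\log^3(Q+|x|+|y|)$. In the window, this function changes by at most $(w^{1/2}+\epsilon^{1/3})\log^3Q$ when $x,y$ move by at most $w$ and $t$ by at most $\epsilon$. The same spatial bound holds for $\cA_i(y)+y^2$, $i\le3$.

\smallskip
(F2) \emph{Gibbs property} \cite{CH}. Given everything else, the top lines on an interval are bridges conditioned to avoid each other and the next line. Raising the lower boundary raises them stochastically. The two-point function of the Airy kernel vanishes quadratically on the diagonal, so $\PP(\cA_i(y)-\cA_{i+1}(y)\le\eta)\le Q^C\eta^3$ for $i=1,2$. With (F1) and a union bound, $\cA_1-\cA_2$ drops below $\eta$ somewhere in the window with probability at most $Q^C\eta$.

\smallskip
(F3) \emph{Barriers} \cite[Thm.~1.21]{DV2}, \cite[Sec.~3]{SV}. The sheet $\cS$ is a function of $\cA$, with $\cS(0,\cdot)=\cA_1$. Fix $y_0$ to the left of the window. For fixed $x>0$, $\cS(x,\cdot)$ is given on $[y_0,\infty)$ by last passage across $\cA$, from boundary values at $y_0$ which are determined by $\cA|_{(-\infty,y_0]}$. Separating off the top line gives
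\begin{equation}\label{bar}
\cS(x,y)-\cA_1(y)=\max\Bigl\{\cS(x,y_0)-\cA_1(y_0),\ \sup_{y_0\le s\le y}\bigl(Z_x(s)-\cA_1(s)\bigr)\Bigr\}.
\end{equation}
Here $Z_x$ is the passage value to the second line. So $Z_x-\cA_2$ is nondecreasing, and $Z_x(y)$ is determined by $\cA|_{(-\infty,y_0]}$ and the lines $\cA_2,\cA_3,\dots$ on $[y_0,y]$. For $x<0$ the mirror image holds with the same $\cA$. By translation, any point can play the role of $x=0$.

\smallskip
(F4) \emph{Reversal.} Let $f$ be a two-sided Brownian motion with drift, with height distributed according to Lebesgue measure, and let $\tilde f=f*\cS$. Then $\tilde f$ has the law of $f$, and $(f,\tilde f)$ has the law of $(\inf_y[\tilde f(y)-\hat\cS(\cdot,y)],\tilde f)$, where $\hat\cS$ is an Airy sheet independent of $\tilde f$.

This is a limit of Burke's property. For a Brownian line $B$ and $f$ of positive drift, put $f_1(y)=\sup_{x\le y}[f(x)+B(y)-B(x)]$ and $\hat B=f+B-f_1$. Then $(f_1,\hat B)$ and $(f,B)$ have the same increments in law \cite{OY}, and $f(x)=\inf_{y\ge x}[f_1(y)-\hat B(y)+\hat B(x)]$. Iterate this, and use the convergence of Brownian last passage percolation to $\cS$ \cite{DOV}. The optimizers are tight by Lemma~\ref{blpp} below, whose proof is independent of the rest of the paper. That lemma also gives (A2) for the landscape, and (F1) gives (A1).

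\begin{lemma}\label{sand}
For fixed $y$ there are independent Brownian motions $\beta_\pm$ such that every profile $f=h*\cS$ satisfies $f(y\pm s)-f(y)\ge\beta_\pm(s)-Q^Cs$ for $0\le s\le1$.
\end{lemma}

\begin{proof}
Base the ensemble to the left of the window. By \eqref{bar}, increments of $f$ to the right of $y$ dominate those of $\cA_1$. By (F2), and conditionally on $\cA$ off $\{1\}\times(y,y+1)$, these dominate the increments of a free bridge. Such a bridge is a Brownian motion $\beta_+$ plus a linear function of slope at most $Q^C$ in absolute value. Thus $\beta_+$ is independent of all profiles on $(-\infty,y]$. By reflection, $\beta_-$ can be built from those profiles and fresh randomness.
\end{proof}

Now let $\beta_\pm$ belong to a second, independent sheet. For a function $f$ and a margin $\eta$, let $\sC^\pm(f)$ be the event that
\[
f(y\pm s)-f(y)+\beta_\pm(s)\le\eta+Q^Cs\qquad(0\le s\le1).
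\]
Both events occur if, for some profile $g$ of the second sheet, $f+g\le f(y)+g(y)+\eta$ on $[y-1,y+1]$. We then say that there is \emph{contact} at $y$. For $f=h*\cS$, Lemma~\ref{sand} gives
\begin{equation}\label{con}
\PP(\sC^\pm(f))\le Q^C\eta,\qquad \PP(\sC^+(f)\cap\sC^-(f))\le Q^C\eta^2 .
\end{equation}

\begin{lemma}\label{two}
Let $\mathsf D=\sC^+(\cA_1)\cap\sC^+(\cA_2)$, and let $E$ be determined by $\beta_-$ and $\cA|_{(-\infty,y]}$. Then $\PP(E\cap\mathsf D)\le Q^C\eta\,\PP(E)$. If $\cA_1(y)-\cA_2(y)\ge\eta^{1/10}$ on $E$, then $\PP(E\cap\mathsf D)\le Q^C\eta^{9/8}\PP(E)$.
\end{lemma}

\begin{proof}
The first bound follows as above. For the second, resample two lines on $[y,y+t]$, where $t=\eta^{1/5}/Q^C$, and remove the lower boundary by monotonicity. The gap is so large that non-intersection has no effect. So the two lines dominate independent Brownian motions $B_1,B_2$ with drift $-Q^C/\sqrt t$.

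The processes $B_1+\beta_+$ and $B_2+\beta_+$ have correlation $\frac12$. Keeping both below $\eta$ confines a planar Brownian motion to a wedge of angle $2\pi/3$. Up to time $t'$ this has probability $O((\eta/\sqrt{t'})^{3/2})$. Take $t'=t/Q^C$ small enough that the drifts have a Girsanov density bounded in $L^6$. H\"older's inequality then gives $C(\eta/\sqrt{t'})^{5/4}\le Q^C\eta^{9/8}$.
\end{proof}

\begin{lemma}\label{smooth}
If two data $h,h'$ differ by at most $\eta$, then the laws of $h*\cL_t$ and $h'*\cL_t$ on the window are within $Q^C\eta^c$ in total variation.
\end{lemma}

\begin{proof}
By scaling, write $\cL_t=\cS*\cS'$, and translate the data into $x>0$. By \eqref{bar}, $f=h*\cS$ equals $\cA_1+U$, where $U$ is the running maximum of $Z-\cA_1$ started from $U(y_0)$, and $Z=\sup_x(h(x)+Z_x)$. (Countably many $x$ suffice.) Define $f',U',Z'$ from $h'$. Then $|Z-Z'|\le\eta$ and $|U-U'|\le\eta$.

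Cut the window into blocks of length $\epsilon=\eta^{1/10}$. The \emph{core} of a block is the part at distance at least $\epsilon^2$ from its ends. Put $\eta_1=Q^C\sqrt\epsilon$. Except with probability $Q^C\eta_1^{1/10}$, we have $\cA_1-\cA_2\ge\eta_1^{1/10}$ throughout. Given all of $\cA$ except $\cA_1$ inside the blocks, $\cA_1$ then consists of independent bridges on which the conditioning has no effect.

Going from left to right, add to each bridge a trapezoid which vanishes at the ends of the block. On the core it equals the value of $U'-U^*$ at the left end, where $U^*$ is computed from $Z$ and the modified line $\cA_1^*$. The heights of the trapezoids grow by at most $\eta$ per block, so they are at most $\eta'=CQ\eta/\epsilon$. By Girsanov's theorem and Pinsker's inequality, the law of $f^*=\cA_1^*+U^*$ is within $Q^C\eta'\epsilon^{-3/2}$ of that of $f$. Also $|f^*-f'|\le3\eta'$.

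Call a block \emph{safe} if $f'-Z'>5\eta'$ on it. On a safe block $U^*$ and $U'$ are constant, so $f^*=f'$ on its core. Hence $f^**\cS'=f'*\cS'$, unless some point outside the safe cores comes within $6\eta'$ of maximizing $f'+\cS'(\cdot,y')$ for some $y'$.

By \eqref{con}, this happens between two given cores with probability at most $Q^C\epsilon^2$. If it happens in an unsafe block with right end $y$, then $f'(y)-Z'(y)\le\eta_1$ by (F1) and (F3). Increments of $f'$ to the right of $y$ then dominate those of both $\cA_1$ and $\cA_2$, up to $\eta_1$. So $\sC^-(f')\cap\mathsf D$ occurs with margin $C\eta_1$. By \eqref{con} and Lemma~\ref{two}, this has probability at most $Q^C\eta_1^{17/8}=Q^C\epsilon^{17/16}$. Sum over the $O(Q/\epsilon)$ blocks.
\end{proof}

Applying (F1) to an initial part of the slab gives two variants, each with total variation cost $Q^C\epsilon^c$. We may change $t$ by $\epsilon$. We may also replace $h$ by \emph{wedge data of mesh $\epsilon$}, which are finite at only one point of each interval of a grid of mesh $\epsilon$, and there equal the supremum of $h$ over that interval. Taking $h'=h+\epsilon$ shows that
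\begin{equation}\label{anti}
\PP\bigl(u<\langle h|\cS|g\rangle\le u+\epsilon\bigr)\le Q^C\epsilon^c .
\end{equation}

\begin{lemma}\label{lip}
If $|\lambda|\le\epsilon$, then $d_Q(\cL_1^\lambda,\cL_1)\le Q^C\epsilon$.
\end{lemma}

\begin{proof}
Only the time parameter needs an argument. Fix $\phi$ and $g$, and let $\Phi_t(h)=\EE\phi(\langle h|\cL_t|g\rangle)$. The differences $\Phi_{t+\epsilon}(h)-\Phi_t(h)$ and $\Phi_{t+2\epsilon}(h)-\Phi_{t+\epsilon}(h)$ are the expectations of the same functional $\Phi_{t/2+\epsilon}-\Phi_{t/2}$, evaluated at $h*\cL_{t/2}$ and at $h*\cL_{t/2+\epsilon}$. So if first differences are at most $Q^C\epsilon^s$, then second differences are at most $Q^C\epsilon^{s+c}$. Summing over dyadic multiples of $\epsilon$ shows that first differences are at most $Q^C\epsilon^{\min(1,s+c)}$, provided $s+c\neq1$. Start from $s=0$ and repeat a bounded number of times.
\end{proof}

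The next lemma says that near a point of contact a profile can be resampled as a free bridge. It is essential that its exponent exceeds $1$.

\begin{lemma}\label{gibbs}
Let $h$ be finite at $n$ points, let $f=h*\cS$, and let $g$ be a profile of an independent sheet. For an interval $J$ of length $w$, let $f^J$ be $f$ with an independent bridge substituted on $J$. Let $\sC_J$ be the event that, off $J$ and within distance $1$ of it, $f+g$ exceeds its values at the two ends of $J$ by at most $Q^C\sqrt w$. If $|\Phi_J(f,g)|\le\one_{\sC_J}$, then for any family of disjoint such intervals,
\[
\sum_J\bigl|\EE\Phi_J(f,g)-\EE\Phi_J(f^J,g)\bigr|\le n^2Q^Cw^{21/20}.
\]
\end{lemma}

\begin{proof}
Let $h$ take the values $h_i$ at $x_1<\dots<x_n$, and put $f_i=h_i+\cS(x_i,\cdot)$. For a given $i$, base the ensemble at $x_i$, so that $f_i=h_i+\cA_1$. Define barriers $Z^j=Z_{x_j}+h_j-h_i$ for $j\ne i$, and $Z^i=\cA_2$. Let $G_i$ be the event that:
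\begin{itemize}
\item $f_j\le f_i$ at the left end of $J$ for $j>i$, and $f_j<f_i$ at the right end for $j<i$;
\item on $J$, all barriers lie at least $Q^C\sqrt w$ below the chord of $\cA_1$.
\end{itemize}
This event does not depend on $\cA_1$ inside $J$. On it, $\cA_1$ is effectively a free bridge on $J$. By \eqref{bar} and its mirror image, $f=f_i$ on $J$, and $f$ off $J$ does not depend on the bridge. The $G_i$ are therefore disjoint, and $\Phi_J(f,g)$ and $\Phi_J(f^J,g)$ have the same integral over each. It remains to bound $\sum_J\PP(\sC_J\setminus\bigcup_iG_i)$.

Suppose that no $G_i$ occurs. Let $i$ be the least index with $f_i=f$ at the left end of $J$. Then the first condition in $G_i$ holds, so some barrier $Z^j$ comes within $Q^C\sqrt w$ of $\cA_1$ on $J$. By reflection assume $j\ge i$, and let $y$ be the right end of $J$. With $\eta=Q^C\sqrt w$, (F1) and (F3) give $f(y)\le f_i(y)+\eta$ and the event
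\[
E_y=\bigl\{Z^j(y)\ge\cA_1(y)-\eta,\quad Z^j\le\cA_1+\eta\text{ on }[y_0,y]\bigr\}.
\]
Since $f\ge h_i+\max(\cA_1,Z^j)$ and $Z^j-\cA_2$ is nondecreasing, $\sC_J$ implies $\sC^-(\cA_1)\cap\mathsf D$ with margin $C\eta$.

Lemma~\ref{two} bounds the cost of $\mathsf D$. For $\sC^-(\cA_1)$, condition on $E_y$ and on $\cA$ off $\{1\}\times(y-1,y)$. Then $\cA_1$ is a bridge conditioned to stay above $\max(\cA_2,Z^j-\eta)$. It dominates a free bridge, so $\sC^-(\cA_1)$ has conditional probability at most $Q^C\eta$. With $E_y'=E_y\cap\{\cA_1(y)-\cA_2(y)\le C\eta^{1/10}\}$, the pair $(i,j)$ therefore contributes at most
\begin{equation}\label{contrib}
Q^C\Bigl(\eta^{17/8}\sum_y\PP(E_y)+\eta^2\sum_y\PP(E'_y)\Bigr).
\end{equation}

By (F2), the points $y$ at which one of the top two gaps is below $Q^C\eta$ contribute at most $Q^C\eta^3/w\le Q^C\eta$ to each sum. This covers the case $j=i$. At any other $y$, resample two lines on $[y,y+Q^2\eta^2]$, where they are effectively free. With conditional probability at least $c$, the difference $\cA_2-\cA_1$ increases by more than $2\eta$ on $[y,y+\eta^2]$. On $E_y$ this rules out $E_{y'}$ for all $y'\ge y+\eta^2$, so it can follow at most $1+\eta^2/w\le Q^C$ of the events $E_y$.

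Hence $\sum\PP(E_y)\le Q^C$. By the bound on the minimal gap in (F2), also $\sum\PP(E_y')\le Q^C\eta^{1/10}$. So \eqref{contrib} is at most $Q^C\eta^{21/10}=Q^Cw^{21/20}$.
\end{proof}

\subsection{Exchanging one slab}

\begin{lemma}\label{local}
Consider a product of at most $K^C$ independent \emph{layers}, of total height $H\ge1$, with data on $[-MH,MH]$. Suppose that each layer has height $1$, except that the first and last may be shorter. Suppose also that each is a product of at most $\log^2(1/\delta)$ admissible slabs of heights at least $K^{-C}$. Then, off a negligible event, every path within $M$ of the maximal weight stays in $[-K^C,K^C]$ and moves at most $M^2$ across each full layer.
\end{lemma}

\begin{proof}
Sum (A1) over the slabs and compare with a straight path. This confines the path to $[-K^C,K^C]$, where the terms $\delta|x|$ are harmless.

Put $M_1=CM\log^2(1/\delta)$. Let $I$ be a union of consecutive layers, of length at least $1$, over which the path has average slope $s$. By Jensen's inequality the weight over $I$ is at most $|I|(M_1-P_W(s))$. If $|s|\le W/2$, it is also at least $-|I|(M_1+s^2)$, by comparison with the straight path. Apply the upper bound to a subinterval $I'$ with $|I'|\ge|I|/4$, and to its complement. Strict convexity shows that the slopes over $I$ and $I'$ differ by at most $C\sqrt{M_1}$. The overall slope is at most $2M$, and $O(\log K)$ such steps lead to any full layer.
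\end{proof}

Consider a product with data, in which one factor $S$ of height $1$ is to be replaced by $S'$. Let $\Gamma$ and $\Gamma'$ be the two maximal weights. Let $\tau$ be the power of two in $[M^{15},2M^{15})$. The exchange is \emph{standard} if the following hold.
\begin{itemize}
\item $S$ and $S'$ are admissible, and Lemma~\ref{local} applies with either one as a layer.
\item Lemma~\ref{local} applies in units of height $\tau$, and one full layer adjacent to $S$ is an admissible slab within $K^C\delta$ of the landscape in $d_W$.
\end{itemize}

Let $f^-$ and $f^+$ be the profiles arriving at the two sides of $S$, restricted to $[-K^C,K^C]$. Put
\[
m(x)=f^-(x)+\sup_{|y-x|\le M^2}f^+(y),\qquad m^*=\sup m .
\]
A cell of the grid $q\mathbb Z$ is \emph{active at level $u$} if $\sup m\ge u-3M^4$ on it. Join active cells at distance at most $M^3$. The convex hulls $A$ of the resulting groups are the \emph{clusters}. Let $A^+$ be the $M^2$-neighborhood of $A$. Let $F_A(u)$ be the distribution function of $\langle f^-|S|f^+\rangle$ with $f^-$ restricted to $A$ and $f^+$ restricted to $A^+$, the profiles being held fixed. Define $F'_A$ from $S'$.

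\begin{lemma}\label{swap}
For a standard exchange and a $1$-Lipschitz $\phi$ with $|\phi|\le K^C$, the difference $\EE\phi(\Gamma')-\EE\phi(\Gamma)$ equals $\EE\,\Xi(f^-,f^+)$ up to a negligible error, where
\[
\Xi=\one_{\mathcal G}\int_{|u-m^*|\le3M^4}\phi'(u)\Bigl[\prod_AF_A(u)-\prod_AF'_A(u)\Bigr]du .
\]
Here $\mathcal G$ is the event that at most $M^C$ cells are active at level $m^*-3M^4$, and its complement is negligible. Moreover $|\Xi|\le M^Cd_W(S,S')$.
\end{lemma}

\begin{proof}
Off a negligible event, $|S|\le2M^4$ on steps of size at most $M^2$, and near-optimal paths take such a step. So $|\Gamma-m^*|\le2M^4$, and $\Gamma>u$ exactly when some cluster produces a value above $u$. By (A2) the clusters contribute independently, which gives the formula. On $\mathcal G$, at most $M^C$ clusters occur as $u$ varies, each of length at most $M^C\le W/2$. This gives the bound on $\Xi$.

It remains to count active cells. Each carries a path within $M^5\le\tau^{1/3}$ of the maximum. Pass to units of height $\tau$, and condition on everything except the adjacent layer, which we may assume precedes $S$. Let $\Gamma_i$ be the best weight of a path which enters this layer in $[i-M^2,i+M^2+1]$ and leaves it in $[i,i+1]$. It suffices to show that at most $M^C$ indices have $\Gamma_i\ge\Gamma-1$.

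Suppose first that the layer is an Airy sheet. Let $m_i$ be the value of $\Gamma_i$ with the sheet replaced by $-(x-y)^2$, and let $\chi$ have law $F_{GUE}$. By (F1) on a grid of $M^C$ points,
\[
\PP(\Gamma_i\ge u-2)\le M^C\PP(\chi\ge u-m_i-3)+\delta^4,\qquad \PP(\Gamma_i>u+2)\ge\PP(\chi>u-m_i+3).
\]
Recall that $\PP(\chi>t)\asymp t^{-3/2}e^{-\frac43t^{3/2}}$ for $t\ge1$. So shifting $t$ by $6$ changes this tail by a factor at most $M$, unless the tail is below $\delta^5$. The actual layer is within $K^C\delta$ of the sheet, and there are at most $K^C$ indices. Hence, for the actual layer,
\[
\sum_i\PP(\Gamma_i\ge u-1)\le M^C\sum_i\PP(\Gamma_i>u+1)+1 .
\]

By (A2), the $\Gamma_i$ split into $O(M^2)$ independent families. If the sum on the right is at least $M^4$, then $\PP(\Gamma\le u+1)$ is negligible. Otherwise, by Chernoff's bound, at most $M^C$ indices have $\Gamma_i\ge u-1$, off a negligible event. Take a union bound over the $M^C$ relevant integers $u$.
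\end{proof}

The lemma also applies to factors $\cL_a*S*\cL_a$ with $W^C\le a\le K$ and $S$ admissible of height $1$, in units of their total height. Indeed, (A1) entered only through Lemma~\ref{local} and the bound $2M^4$. Property (A2) was used only for intervals $I$ of length at most $W$ at distances at least $M^3/2$. By (A1) and (F1), a near-optimal path with ends in $I$ crosses $S$ within $M$ of $I$, so this form of (A2) is inherited from the three factors.

\subsection{The response to one slab}

\begin{lemma}\label{linear}
One can assign a vector $\bc(S)\in\RR^4$ to each admissible slab of height $1$ and period $q$, so that $|\bc(S)|\le W^Cd_W(S,\cS)$, the map $\lambda\mapsto\bc(\cL_1^\lambda)$ is continuous, and the following holds. Suppose $d_W(S^i,\cS)\le\delta_1$ for $i=1,2$, where $\delta\le\delta_1\le K\delta$. Let $W^C\le a\le K$, let $h,g$ be data on an interval of length $2Wa^{2/3}$, and let $\phi$ be $1$-Lipschitz with $|\phi|\le K$. Then
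\begin{equation}\label{resp}
\bigl|\EE\phi(\langle h|\cL_a*S^1*\cL_a|g\rangle)-\EE\phi(\langle h|\cL_a*S^2*\cL_a|g\rangle)\bigr|\le W^C\bigl(|\bc(S^1)-\bc(S^2)|+\delta_1a^{-0.69}\bigr),
\end{equation}
where the three factors are independent.
\end{lemma}

\begin{proof}
We allow data on $[-Qa^{2/3},Qa^{2/3}]$ with $W\le Q\le W^2$. Until Step 5 we assume that they are wedge data of mesh $a^{-0.005}$ in units of height $a$. Restrict $f^-=h*\cL_a$ and $f^+=\cL_a*g$ to $\Omega=[-4Qa^{2/3},4Qa^{2/3}]$. By (F1), off a negligible event,
\begin{equation}\label{reg}
|f^\pm(x)-f^\pm(y)|\le\min\bigl(M+\tfrac12|x-y|,\ W^C(1+|x-y|)^{1/2}\bigr).
\end{equation}
In particular, for each fixed endpoint the best step across the middle slab has size at most $M^2$. Negligible errors are omitted below.

\smallskip
\emph{Step 1: a sum of local terms.} Apply Lemma~\ref{swap} to the exchange of $\cS$ for $S^i$. By \eqref{anti} and monotonicity, $\sup_u|F_A-F'_A|\le W^C\delta_1^c$. So the difference of products in $\Xi$ may be replaced by
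\[
\sum_A(F_A-F_A')\prod_{B\ne A}F_B ,
\]
with total error $W^C\delta_1^{1+c}$, which is smaller than the right side of \eqref{resp}. With $\tilde f=f^-*\cS$, the last product is the conditional probability that $\tilde f+f^+\le u$ off $A^+$.

Take $u=0$ and $T=3W$. If $x\in q\mathbb Z$ is the left end of a cluster $A$ of length at most $W/2$ on which $m\le3M^4$, put
\[
\psi_x=(F_A(0)-F'_A(0))\,\one\{\tilde f+f^+\le0\text{ on }[x-T,x+T]\setminus A^+\}.
\]
Otherwise put $\psi_x=0$. Averaging over $\cS$ only, define
\[
\Psi_x=\EE_\cS\bigl[\psi_x\,\one\{\tilde f+f^+\le0\text{ on }\Omega\setminus[x-T,x+T]\}\bigr].
\]
Let $\Psi_x(u)$ be the same quantity for $f^--u$. The effect of the exchange is then
\[
\sum_x\EE\,\Phi_x,\qquad\text{where}\quad \Phi_x=\int\phi'(u)\Psi_x(u)\,du .
\]
Only $|x|\le2Qa^{2/3}$ contribute. We have $\int|\Psi_x(u)|du\le W^C\delta_1$. By \eqref{reg}, $\Psi_x(u)$ is negligible unless $Y=u-f^--f^+$ satisfies
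\begin{equation}\label{supp}
Y\ge-W^C\text{ on }\Omega,\qquad|Y(x)|\le W^C .
\end{equation}

\smallskip
\emph{Step 2: moments.} Regard $\tilde f$ and $f^+$ as given. Substitute $f^-(x)=\inf_{|y-x|\le M^2}[\tilde f(y)-\hat\cS(x,y)]$ into $\psi_0$, and average over $\hat\cS$. The result is a functional $\bar\psi$ of $\tilde Y=-\tilde f-f^+$ and of the increments of $\tilde V=\tilde f-f^+$ on $[-T,T]$. Set it to zero when these exceed $W^3$ in size, which has a negligible effect below.

Let $\tilde Y,\tilde V$ be independent Brownian motions of variance $4$, with $\tilde Y(-T)$ distributed according to Lebesgue measure. Write $y=\tilde Y(-T)$, $y'=\tilde Y(T)$ and $v=\tilde V(T)-\tilde V(-T)$. Let $m_1,\dots,m_5$ be the integrals of $\bar\psi$ against
\[
yy',\qquad yy'v,\qquad yy'v^2,\qquad y^3y',\qquad yy'^3 ,
\]
and define $\bc=(m_1,m_2,m_3,m_4+m_5)$. The bound on $\bc$ and its continuity in $\lambda$ are immediate, because $F_A-F_A'$ is integrated over the height.

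Now let $\psi$ be the difference of the local terms for $S^1$ and $S^2$. We subtract two auxiliary terms from it. Each is built from functions of the endpoint values of $\tilde Y$ and the increment of $\tilde V$, supported where these are at most $W^C$, multiplied by $\one\{\tilde Y\ge0\text{ on }[-T,T]\}$. The five monomials are linearly independent, so any moments can be produced in this way, with a loss of $W^C$ in size.

The first term has size $W^C|\bc(S^1)-\bc(S^2)|$ and removes $m_1,m_2,m_3$ and $m_4+m_5$. By \eqref{supp} and \eqref{con}, its total contribution is at most $W^C|\bc(S^1)-\bc(S^2)|$.

For the second, take such a function of the values at $\pm(T-q)$, with $m_1=1$, and subtract it from its translate by $q$. For Brownian motion of variance $4$ killed at $0$, both $y$ and $y^3-12ty$ are martingales. So the difference has moments $(0,0,0,12q,-12q)$, and a multiple of size $W^C\delta_1$ removes $m_4-m_5$. Its contribution telescopes in $x$.

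We may thus assume that $m_1=\dots=m_5=0$. The bounds of Step 1 remain valid.

\smallskip
\emph{Step 3: averaging over bridges.} For $W^C\le w\le a^{2/3}$, let $\Psi^w_x(u)$ and $\Phi_x^w$ be the averages obtained by substituting independent bridges for $f^\pm$ on $[x-w,x+w]$. We claim that, under \eqref{reg},
\begin{equation}\label{cube}
|\Psi_x^w(u)|\le W^C\delta_1w^{-3}.
\end{equation}

Take $x=u=0$. By \eqref{supp} we may assume $|Y(\pm w)|\le W^C\sqrt w$. Let $H=W^C$ be much larger than the bounds in \eqref{supp} and than $M^5$, and assume $w\ge H^3$. Let $b_-$ be the first integer after $-3w/4$ with $|Y|\ge H$, and let $b_+$ be the last such integer before $3w/4$. Off a negligible event, $|b_\pm|\ge w/2$.

If $Y(b_-)\le-H$ or $Y(b_+)\le-H$, then $\Psi_0$ is negligible. Otherwise no path near $b_\pm$ can reach the level $0$. By (A2), $\Psi_0$ then factors as $F$ times a number in $[0,1]$. Here $F$ is $\Psi_0$ computed with $f^\pm$ restricted to $[b_-,b_+]$, and the other factor depends only on $f^\pm$ outside this interval.

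By the strong Markov property it suffices to bound the bridge average $\bar F$ of $F$, for fixed $b_\pm$. This is a function of three variables: $Y(b_-)$, $Y(b_+)$ and the increment of $f^--f^+$. The first two lie in $[H,W^C\sqrt w]$, and the third is at most $W^C\sqrt w$ in size. Under the bridges on $[-w,w]$ they have a bounded joint density. So an error of negligible Lebesgue integral is allowed.

To estimate $\bar F$, let $f^\pm$ be independent two-sided Brownian motions with drifts in $[-\frac14,\frac14]$, and give $f^-$ Lebesgue height. Let $G$ be a function of the three variables, supported in the above range, with $|G|\le1$. By (F4) and (A2), given $\tilde f$, the values $f^-(b_\pm)$ are independent of $f^-$ on $[-T,T]$. Hence
\[
\EE[\bar FG]=\EE\bigl[\bar\psi\,\one\{\tilde Y\ge0\text{ on }[b_-,b_+]\setminus[-T,T]\}\,G\bigr].
\]

Condition on $G$ and on $\tilde f,f^+$ off $[-w/4,w/4]$. Let $z,z'$ be the values of $\tilde Y$ at $\mp w/4$, and let $v_0$ be the increment of $\tilde V$ between these points. Off a negligible event, all three are at most $W^C\sqrt w$ in size. Let $p_t$ be the heat kernel of variance $4t$, put $p_t^+(z,y)=p_t(z-y)-p_t(z+y)$, and let $t=w/4-T$. The conditional expectation of $\bar\psi$, times the indicator of the wall inside $[-w/4,w/4]$, is the integral of $\bar\psi$ against
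\[
\frac{p_t^+(z,y)\,p_t^+(z',y')\,p_{2t}(v_0-v)}{p_{w/2}(z-z')\,p_{w/2}(v_0)} .
\]

This function is odd in $y$ and in $y'$. Its Taylor polynomial of degree four in $(y,y',v)$ is therefore a combination of our five monomials, and contributes nothing. On the support of $\bar\psi$, its fifth derivatives are at most $W^Cw^{-1/2}w^{-5/2}$. So $|\EE[\bar FG]|\le W^C\delta_1w^{-3}\EE|G|$. Take $G=\operatorname{sign}\bar F$ where $|\bar F|$ exceeds twice this bound, and $G=0$ elsewhere. Averaging over the drifts shows that the excess has negligible Lebesgue integral. This proves \eqref{cube}.

\smallskip
\emph{Step 4: summing over scales.} Let $J=[x-2w,x+2w]$. By \eqref{supp}, $\Psi^w_x(u)$ is negligible except for $u$ in an interval of length $W^C\sqrt w$. So $|\Phi_x^w|\le W^C\delta_1w^{-5/2}\one_{\sC_J}$, with $\sC_J$ read in units of height $a$. Substituting bridges on $J$ turns $\Phi_x^w$ into $\Phi_x^{2w}$.

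The intervals $J$ split into $O(w)$ disjoint families. Apply Lemma~\ref{gibbs} to $f^-$ and then to $f^+$, with $n^2\le W^Ca^{0.01}$. This gives
\[
\sum_x\bigl|\EE\Phi_x^w-\EE\Phi_x^{2w}\bigr|\le W^C\delta_1\,w^{-3/2}\,a^{0.01}\,(w/a^{2/3})^{21/20}= W^C\delta_1w^{-0.45}a^{-0.69}.
\]
The passage from $\Phi_x$ to the first scale $w=W^C$ costs $W^C\delta_1a^{-0.69}$ in the same way, using $|\Phi_x|\le W^C\delta_1$. At the last scale $w\asymp a^{2/3}$ we have $\sum_x|\EE\Phi_x^w|\le W^C\delta_1a^{-1}$. Summing over dyadic $w$ proves \eqref{resp} for wedge data.

\smallskip
\emph{Step 5: general data.} Let $N(a,Q)$ be the supremum of the left side of \eqref{resp} over all data on $[-Qa^{2/3},Qa^{2/3}]$. That left side is bounded by means of the profiles at distance $a/2$ from the middle slab: the difference in \eqref{resp} is the expectation of a functional of these profiles, and the functional is at most $N(a/2,4Q)$ in size. By Lemma~\ref{smooth}, passing to wedge data changes the laws of these profiles by at most $W^Ca^{-c}\le1/W$. Hence
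\[
N(a,Q)\le W^C\bigl(|\bc(S^1)-\bc(S^2)|+\delta_1a^{-0.69}\bigr)+N(a/2,4Q)/W .
\]
Iterate $\lceil3/\omega\rceil$ times, and finish with the trivial bound $N\le2K$.
\end{proof}

\subsection{Proof of Proposition \ref{step}}\label{s:step}

Let $S^1$ and $S^2$ be $\delta_1$-good, where $\delta\le\delta_1\le K\delta$ and $S^2$ is one of the models $\cL^\lambda$. Write $\bc(S^i)$ for $\bc(S_1^i)$. We first prove that, for integers $n\in[W^{11},K]$ and in units of height $n$,
\begin{equation}\label{pair}
d_{W^3}(S_n^1,S_n^2)\le W^C\bigl(n^{2/3}|\bc(S^1)-\bc(S^2)|+\delta_1n^{-1/50}\bigr).
\end{equation}

In the original units, the data lie on an interval of length $W^3n^{2/3}$, which we translate to the origin. The test function $\phi$ is $1$-Lipschitz and bounded by $n^{1/3}$, and the resulting bound is to be divided by $n^{1/3}$. For $S=S^1$ or $S^2$, let $\Delta_j$ be the effect on $\EE\phi$ of replacing the $j$th unit slab of $\cL$ by that of $S$, when all earlier slabs come from $S$ and all later ones from $\cL$. Then $\sum_j\Delta_j$ is the effect of replacing $\cL_n$ by $S_n$. Let $\Delta_j^0$ be the effect when all other slabs come from $\cL$.

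All exchanges below are standard. The slope condition in Lemma~\ref{local} follows from $n\ge W^{11}$ and the stated choices of scale. Layers are cut into slabs by binary expansion, and on one side of the exchanged factor there is a long stretch taken from a single model. In particular $|\Delta_j|\le M^C\delta_1$, and we use this for the $j$ within $W^C$ of either end.

\smallskip
\emph{Linearization.} For the other $j$ we claim that $|\Delta_j-\Delta_j^0|\le\delta_1/K$.

Let $\theta\asymp K^{-4}$ be a power of two. In both terms of $\Delta_j$, replace the slab of height $\theta$ just before time $j-1$ by a slab of $\cL$. By Lemma~\ref{swap} this costs $M^C\theta^{1/3-1/100}\delta_1\le\delta_1/(2K)$.

Let $f'$ and $f$ be the profiles at time $j-1-\theta$ under $S$ and under $\cL$, restricted to an interval $[-K^C,K^C]$ containing the near-optimal paths. By Lemma~\ref{swap}, it remains to compare $\EE\,\Xi(f'*\cL_\theta,f^+)$ with $\EE\,\Xi(f*\cL_\theta,f^+)$, where $|\Xi|\le M^C\delta_1$.

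Cut the interval into $K^C$ short pieces, and let $\Gamma_i$ be the supremum of the profile over the $i$th piece. By Lemma~\ref{smooth} and its variant for wedge data, the conditional expectation of $\Xi$ is within $\delta_1K^{-2}$ of a H\"older function of $(\Gamma_i)$. After mollification it is within $2\delta_1K^{-2}$ of a function $F((\Gamma_i))$ whose derivatives of orders one to four are at most $K^C\delta_1$. None of these constants depends on $C_0$.

We compare the two expectations of $F$ by exchanging slabs of height $\rho\asymp K^{-C_0}$ one at a time. For one such exchange, condition on the other slabs and use units of height $\rho$. Each $\Gamma_i$ has the form $\langle f^-|\cdot|f_i^+\rangle$, with the same $f^-$, and lies within $2M^4$ of the corresponding $m_i^*$. Expand $F$ to third order about $(m_i^*)$. In the original units the remainder is at most $K^C\delta_1\rho^{4/3}$.

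The other terms are moments of at most three of the variables $\Gamma_i-m_i^*$. They are integrals of joint distribution functions, and
\[
\{\Gamma_{i_l}\le u_l\text{ for }l=1,2,3\}=\bigl\{\langle f^-|\cdot|\max_l(f^+_{i_l}-u_l)\rangle\le0\bigr\}.
\]
For these combined data, an optimal path is optimal for one of the three indices. A cell that is active near the maximum is likewise so for one of them. So the proof of Lemma~\ref{swap} applies for all $(u_l)$ at once, and the moments agree up to $M^C\delta_1\rho^{-1/100}$.

Summing over at most $K/\rho$ exchanges gives the error $K^C\delta_1(\rho^{1/3}+\delta_1\rho^{-2})$. This is at most $\delta_1K^{-2}$ once $C_0$ is large and $\kappa$ is then small. The claim follows.

\smallskip
\emph{Summing the responses.} Let $D$ be the distance from slab $j$ to the nearer end, and put $a=D/W^{11}$. The difference $\Delta_j^0(S^1)-\Delta_j^0(S^2)$ is the effect of exchanging $\cL_a*S^1_{j-1,j}*\cL_a$ with $\cL_a*S^2_{j-1,j}*\cL_a$ inside the landscape. Translate so that $S^1_{j-1,j}$ has the law of $S^1_1$. By Lemma~\ref{swap}, the remark after it, and Lemma~\ref{linear}, the difference is at most
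\[
W^C\bigl(|\bc(S^1)-\bc(S^2)|+\delta_1D^{-0.69}\bigr).
\]
Sum over $j$ and divide by $n^{1/3}$. Since $0.31-\frac13<-\frac1{50}$, this gives \eqref{pair}.

\smallskip
\emph{Choice of $\lambda$.} Let $\epsilon=W^{C_1}\delta$, with $C_1$ to be chosen, and write $\bc(\lambda)=\bc(\cL^\lambda)$. For $|\lambda|\le\epsilon$, the model $\cL^\lambda$ is $W^C\epsilon$-good by Lemma~\ref{lip}.

In units of height $n$, the variable $\cL_n^\lambda(0,z)$ has the law of
\[
(1+\lambda_1)\Bigl[(1+\lambda_2)^{1/3}\chi-\frac{z^2}{1+\lambda_2}\Bigr]+n^{2/3}\lambda_3+n^{1/3}\lambda_4z .
\]
Its scale, together with its locations for $z=0,\pm1$, determines $\lambda$ with a non-degenerate Jacobian. Therefore $d_{W^3}(\cL_n^\lambda,\cL_n^{\lambda'})\ge c|\lambda-\lambda'|$ on the ball of radius $\epsilon$.

Apply \eqref{pair} with $n=W^{C_2}$, where $C_2$ is large enough that its last term is below $c\epsilon/2$. We obtain
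\[
|\bc(\lambda)-\bc(\lambda')|\ge\epsilon W^{-C_3}\qquad\text{whenever }|\lambda-\lambda'|\ge\epsilon ,
\]
with $C_3$ independent of $C_1$. Thus the homotopy $\bc(\lambda)-\bc(-t\lambda)$, $0\le t\le1$, does not vanish on the sphere $|\lambda|=\epsilon$. It joins $\bc$ to an odd map, so by Borsuk's theorem $\bc$ has nonzero degree about the origin.

The image of the ball therefore contains every vector of length less than $\epsilon W^{-C_3}$. For large $C_1$ this includes $\bc(S)$. Choose $\lambda$ with $\bc(\lambda)=\bc(S)$ and apply \eqref{pair} once more. \qed

\subsection{Tail bounds for the lattice model}\label{s:tails}

Extend the weights to $\mathbb Z^2$. For Theorem~\ref{main}, attach $X_i^j$ to the horizontal edge ending at $(i,j)$. For Corollary~\ref{site}, normalize the weights and attach them to sites. Fix $\ell\ge1$. Let $G_{s,t}(x,y)$ be $\ell^{-1/2}$ times the largest weight of an up/right path through the rows $s+1,\dots,t$, from column $\lfloor\ell(s+2x)\rfloor$ to column $\lfloor\ell(t+2y)\rfloor$. This is a model, and $L(N,k)=\sqrt\ell\,G_k(0,0)$ when $\ell=N/k$.

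We compare $G$ with
\[
\mathcal R^\Theta_t(x,y)=\sigma_1\cL_{\sigma_2t}(x,y)+\mu t+\nu(y-x),\qquad\Theta=(\sigma_1,\sigma_2,\mu,\nu),
\]
starting from $\Theta_0=(1,1,2,2)$. The parameters $\sigma_1,\sigma_2$ will stay near $1$. Subtracting the linear terms and rescaling weight and space by bounded factors turns $\mathcal R^\Theta$ into $\cL$. Admissibility and goodness of $G$ refer to these coordinates.

Consider a slab of $\rho$ rows, in units of height $\rho$ and with the linear terms subtracted. For a lattice path $\pi$ from $x$ to $x+z$, let $\wt(\pi)$ be its weight. Let $\ran(\pi)\ge|z|$ be its largest displacement from $x$ in these coordinates. Put $b=\sigma_1/\sigma_2$. Define $\sT(V,s)$ to be the least $\sT\ge0$ such that, for all $x\in[0,1]$,
\begin{equation}\label{T}
\wt(\pi)\le\sT-\max\{bP_V(z),\,s\ran(\pi)\}\ \text{ for all }\pi,\qquad
\max_{\pi:x\to x+z}\wt(\pi)\ge-\sT-bz^2\ \text{ for }|z|\le V .
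\end{equation}
Suppose that each path weight changes by at most $E+V^{-3}\ran(\pi)$, and $b$ by at most $V^{-3}$. For large $V$ and $s\ge c$, it follows directly from \eqref{T} that
\begin{equation}\label{pert}
\sT_{\rm new}(V/2,s/2)\le2\sT(V,s)+E+C .
\end{equation}
Here we use that an optimal path with $|z|\le V$ has range at most $(2\sT+bV^2)/s$. Let $\|Z\|$ be the least $A$ with $\EE e^{|Z|/A}\le2$.

\begin{lemma}\label{blpp}
There is an absolute $s_0\in(0,1]$ with the following property. For Brownian last passage percolation across $\rho=2^m$ lines, with parameters $\Theta_0$, we have $\limsup_m\|\sT(V,s_0)\|\le C\log V$ for every $V\ge2$.
\end{lemma}

\begin{proof}
Let $\Gamma(t)$ be the passage time across $\rho$ lines over a length $t$. The one-point bounds of \cite{LR} give $\|\Gamma(t)-2\sqrt{\rho t}\|\le Ct^{1/2}\rho^{-1/6}$. By \cite{DV1}, moving either endpoint by $s\le Ct\rho^{-1/3}$ changes $\Gamma(t)-2\sqrt{\rho t}$ by a variable of norm at most $C\sqrt s$. By chaining, the first bound holds for the supremum over endpoints in a box of side $O(\rho^{2/3})$, provided $t\ge\rho/8$.

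The kernel equals $\rho^{-1/3}(\Gamma(t)-\rho-t)$ with $t=\rho+2z\rho^{2/3}$. Its deterministic part is $-\rho^{-1/3}(\sqrt t-\sqrt\rho)^2$. This is concave in $z$, tends to $-z^2$ locally uniformly, and is at most $C-c|z|$ for every $\rho$.

Take a union bound over boxes. For $t\ge2\rho$, use Gaussian concentration, with variance proxy $O(z)$ in these units. For $t<\rho/8$, extend the path along the last line to length $\rho/8$. This yields the two bounds in \eqref{T} that involve $z$. It also shows that $\sup_{x\in[0,1],z}[\text{kernel}+s_1|z|]$ has bounded norm, for all $\rho$ and some absolute $s_1\in(0,1]$.

Finally, cut a path of range $r$ at the row where its displacement is largest. Each part splits into aligned dyadic blocks of rows, at most one of each height $2^{-i}\rho$. By a union bound, such a block contributes at most
\[
2^{-i/3}\bigl(\sT^*+Ci+C\log(2+r)\bigr)-s_1|z_i| ,
\]
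where $z_i$ is its displacement and $\|\sT^*\|\le C$. Since $\sum|z_i|\ge r-1$, we may take $s_0=s_1/2$.
\end{proof}

A range bound implies (A2). By planarity, between any two points of $[x_1,x_2]$ there is an optimal path lying between the optimal paths from $x_1$ to $x_1$ and from $x_2$ to $x_2$. These have range at most $CM$ by \eqref{T}, so distant squares use disjoint sets of weights. For Brownian last passage percolation this property passes to the limit $\cS$.

Fix small $\zeta\le\frac1{200}$ and $\delta_0$, and a power of two $r_0$. For powers of two $\rho$, put
\[
\delta(\rho)=\delta_0(\rho/r_0)^{-\zeta},\qquad V(\rho)=\delta(\rho)^{-2\omega},\qquad M(\rho)=\delta(\rho)^{-\gamma/2}.
\]
We only use heights for which
\begin{equation}\label{mom}
\EE|X_1^1|^p\,\rho^{(5-p)/3}\ell^{1-p/2}\le\delta(\rho)^{10}.
\end{equation}
At height $\rho$, the \emph{truncated} model sets to zero all weights larger than $\rho^{1/3}\sqrt\ell$ in absolute value. We say that $(T_\rho)$ holds if $\|\sT(V(\rho),s_0)\|\le M(\rho)$ for every translate of the truncated slab.

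Suppose that $\Theta$ is later changed by at most $V(\rho)^{-3}/C$ in these units. Then \eqref{pert} gives the weaker bound
\begin{equation}\label{weak}
\|\sT(V(\rho)/2,s_0/2)\|\le3M(\rho).
\end{equation}

By \eqref{mom}, the removed weights within distance $D\ge1$ of the origin have expected total absolute size at most $CD\delta(\rho)^{10}$, in units of height $\rho$. By the maximal ergodic inequality, with probability $1-C\delta(\rho)^8$ this total is at most $\delta(\rho)^2D$ for all $D\ge1$. Combine this with \eqref{pert}, \eqref{weak} and a union bound over starting points. It follows that the untruncated slab is admissible for any $\delta$ between $\delta(\rho)^{9/10}$ and $\delta(\rho)^{11/10}$.

\begin{lemma}\label{tails}
Let $n\asymp M(\rho)^{1/2}$ be a power of two. Suppose that \eqref{weak} holds, and that $d_{V(\rho)}(G_\rho,\mathcal R^\Theta_\rho)\le\delta(\rho)^{1/2}$ in units of height $\rho$. Then $(T_{n\rho})$ holds.
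\end{lemma}

\begin{proof}
Use units of height $\rho$ and the truncation at that height. Write $\delta,V,M$ for $\delta(\rho),V(\rho),M(\rho)$. Put $\Lambda=\log^4(1/\delta)$ and $V'=2V(n\rho)n^{-1/3}$, so that $1\le V'\le V/100$. For the $j$th slab $S_j$, let $\sT_{j,i}$ be the variable in \eqref{weak} for starting points in $[i,i+1]$. Call $(j,i)$ \emph{bad} unless:
\begin{itemize}
\item $\sT_{j,i}\le V$;
\item $S_j(x,x+z)\le\Lambda-bz^2$ for $x\in[i,i+1]$ and $|z|\le V/8$;
\item $S_j(i,i+z)\ge-\Lambda-bz^2$ for integers $|z|\le V/8$.
\end{itemize}
On a unit square, $(x-y)^2$ is a function of $x$ plus a function of $y$, up to $O(1)$. So the last two conditions reduce to $O(V)$ tests of the form $\langle h|S_j|g\rangle$. By (F1), the closeness hypothesis and the bound on removed weights, $\PP(\text{bad})\le\delta^{1/3}$.

In all cases,
\begin{equation}\label{box}
S_j(x,x+z)\le\Lambda+\sT_{j,i}\one_{\rm bad}-bP_{2V'}(z)\qquad(x\in[i,i+1]).
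\end{equation}
Indeed, for $|z|>V/8$ we have $b(P_{V/2}(z)-P_{2V'}(z))\ge V$.

Define
\[
\xi_j=\sup_i\Bigl[\sT_{j,i}\one_{\rm bad}-\frac{s_0(|i|-3nV)_+}{8n}\Bigr]_+ ,
\]
and let $\xi^*$ be the supremum over $i$ and $j$ of the same expression without the indicator. The $\xi_j$ are independent, and $\PP(\xi_j>t)\le\min(\delta^{1/4},V^Ce^{-t/3M})$. Hence $\|\sum_j\xi_j\|\le CM$ and $\|\xi^*\|\le C\Lambda M$.

Consider a path across the $n$ slabs, started in $[0,n^{2/3}]$, with steps $z_j$. We verify the three bounds in \eqref{T}.

First sum \eqref{box}, using $bP_{2V'}(z)\ge bP_{V'}(z)+(|z|-V)_+$. The last terms pay for the penalties in the $\xi_j$. Jensen's inequality then gives the upper bound involving $z$.

For the range, use the range bound of \eqref{weak} in the slab where the displacement is largest. In the other slabs use \eqref{box}, together with $bP_{2V'}(z)\ge|z|-C$. After paying the penalties, a multiple $s_0/4$ of the range remains.

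For the lower bound, follow the straight line rounded to integers, and use $\xi^*$ in the first and last slabs.

In units of height $n\rho$, these bounds give
\[
\|\sT(2V(n\rho),2s_0)\|\le Cn^{-1/3}(n+M)\Lambda\le M^{9/10}.
\]

It remains to restore the weights between the two truncation levels. In the new units each has size at most $1$, and by \eqref{mom} their expected total is at most $\delta^9$ per unit length. By the exponential maximal inequality, they change path weights by at most $E+\delta\ran(\pi)$, where $\|E\|\le C$. Apply \eqref{pert}.
\end{proof}

\subsection{Conclusion}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{main}]
Replacing $X_i^j$ by $-X_i^j$ turns $L$ into $-R$, so we treat only $L$. In case (a), take $10\zeta\le(p-5)/3$. Then \eqref{mom} holds for all $\rho$ once $\ell$ is large. In case (b), the condition on $\alpha$ says that $k^{(5-p)/3}\ell^{1-p/2}$ is at most a negative power of $N$. So for small $\zeta$ and large $N$, \eqref{mom} holds for all $\rho\le k$.

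At stage $m$ the unit of height is $r_m$ rows. We take $\delta=\delta(r_m)$, with $M,W,K$ as before. Let $r_{m+1}=K'r_m$, where $K'\asymp K^{1/2}$ is a power of two. We construct parameters $\Theta_m$ with the following property. For all powers of two $\rho$ with $\rho/r_m\in[K^{-C_0},W^{12}]$, the bound \eqref{weak} holds, and
\begin{equation}\label{ind}
d_{V(\rho)}(G_\rho,\mathcal R_\rho^{\Theta_m})\le\delta\,(r_m/\rho)^{1/100}\quad\text{in units of height }\rho .
\end{equation}
For all heights involved, $\delta(\rho)=\delta^{1+O(\kappa)}$. So $W^{3/2}\le V(\rho)\le W^{5/2}$, and these properties make $G$ a $W\delta$-good model.

\smallskip
\emph{The first stage.} Fix $\delta_0$ small. Only finitely many ratios $\rho/r_0$ occur. Choose $r_0$ so large that Brownian last passage percolation satisfies \eqref{ind} and $(T_\rho)$ for $\Theta_0$, with room to spare. This is possible by its convergence to $\cL$ \cite{DOV} and Lemma~\ref{blpp}.

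Now let $\ell\to\infty$. Donsker's theorem transfers \eqref{ind} to $G$. To transfer $(T_\rho)$, let $B_j$ be the rescaled partial sums of the truncated $j$th row, and put
\[
\xi_j=\sup_{s\le t}\Bigl[B_j(t)-B_j(s)-\frac{t-s}4-\frac{|s|}{4\rho}\Bigr].
\]
For sites, use the left limit of $B_j$ at $s$. The $\xi_j$ are independent. Since $\log\EE e^{\theta B_j(1)}\to\theta^2/2$ for each $\theta$, the moments $\EE e^{\xi_j/4}$ are bounded uniformly in large $\ell$. A path of horizontal length $t\ell$ satisfies
\[
\wt(\pi)\le\rho^{-1/3}\Bigl(\sum_j\xi_j-t/2+C\rho\Bigr),
\]
while the penalties in \eqref{T} are at most $\rho^{-1/3}(t+\rho)/4$ if $r_0$ is large. The lower bound in \eqref{T} is controlled by a path along a single row. Hence long paths are irrelevant, $\sT$ converges in law, and $e^{\sT/M(\rho)}$ is uniformly integrable. So stage $0$ holds for all $\ell\ge\ell_0(\delta_0)$.

\smallskip
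\emph{The inductive step.} Proposition~\ref{step} provides $\Theta_{m+1}$, with
\begin{equation}\label{change}
|\Delta\sigma_1|+|\Delta\sigma_2|+r_m^{2/3}|\Delta\mu|+r_m^{1/3}|\Delta\nu|\le W^C\delta\le\delta(r_m)^{1/2}.
\end{equation}
At stage $m+1$, the bound required in \eqref{ind} is $\delta K'^{\,1/100-\zeta}(r_m/\rho)^{1/100}$. For $\rho/r_m\ge W^{11}$, it follows from the proposition, since $W^C\le K'^{\,1/200}$. For smaller $\rho$, it follows from \eqref{ind} and Lemma~\ref{lip}, since the change of parameters adds at most $W^C\delta$. The heights needed at stage $m+1$ lie in $[K^{-C_0}r_m,Kr_m]$, so all of them are covered.

Lemma~\ref{tails}, applied to the new heights in increasing order, gives $(T_\rho)$ for them. The changes \eqref{change} decrease geometrically. So $\sigma_1,\sigma_2$ stay within $C\delta_0^{1/2}$ of $1$, and \eqref{weak} persists at all earlier heights for all later parameters.

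\smallskip
\emph{The limit.} Given $k$, let $m$ be the last stage with $W^{12}r_m\le k$, and put $n=\lfloor k/r_m\rfloor$. Then $W^{11}\le n<K-1$, and $\delta(r_m)\to0$ as $k\to\infty$, uniformly in $\ell$. Take $\mu$ and $\sigma=\sigma_1\sigma_2^{1/3}$ from $\Theta_{m+1}$. By Proposition~\ref{step},
\[
\frac{G_t(0,0)-\mu t}{\sigma k^{1/3}}\Longrightarrow F_{GUE}\qquad\text{for }t=nr_m\text{ and }t=(n+1)r_m .
\]

By superadditivity, the same holds for $t=k$, provided that a stretch of fewer than $r_m$ rows has centered passage time at least $-o(k^{1/3})$ in probability. To see this, cut the stretch into dyadic slabs. By (A1), those of height at least $k^{1/4}$ lose at most $CMr_m^{1/3}=o(k^{1/3})$ in total, with probability tending to $1$. The others lose $O(k^{1/4})$ along any fixed path.

In case (a) the induction continues indefinitely, and the parameters converge to limits $\mu(\ell)$ and $\sigma(\ell)$. By \eqref{change} and the choice of $m$, we have $k|\mu(\ell)-\mu|=o(k^{1/3})$ and $\sigma(\ell)-\sigma\to0$, uniformly in $\ell\ge\ell_0$. This gives the stated convergence. The limits $\mu(\ell)$ and $\sigma(\ell)$ are determined by the limit theorem itself, so they do not depend on $\delta_0$. They lie within $C\delta_0^{1/2}$ of $2$ and $1$ when $\ell\ge\ell_0(\delta_0)$. Hence they tend to $2$ and $1$.

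In case (b) we have $\ell\to\infty$. Letting $\delta_0\to0$ sufficiently slowly gives $\sigma\to1$ and $\mu_{N,k}:=\mu\to2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{site}]
Every path from $(1,1)$ to $(N,k)$ has $N+k-1$ sites, so we may assume $m=0$ and $v=1$. Changing signs reduces $L^f$ to $L^l$. Sections~\ref{s:tails} and \ref{s:end} apply to site weights as written, and $L^l(N,k)=\sqrt\ell\,G_k(1/(2\ell),0)$ with $\ell=N/k$. Proposition~\ref{step} is uniform in the endpoints, and moving the starting point by $1/(2\ell)$ changes the centering of $G_k$ by $O(1)$. The conclusion follows as above.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} A. Auffinger, J. Baik and I. Corwin, Universality for directed polymers in thin rectangles, arXiv:1204.4445.
\bibitem{BS} J. Baik and T. M. Suidan, A GUE central limit theorem and universality of directed first and last passage site percolation, \emph{Int. Math. Res. Not.} (2005), 325--337.
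\bibitem{BBP} G. Biroli, J.-P. Bouchaud and M. Potters, On the top eigenvalue of heavy-tailed random matrices, \emph{Europhys. Lett.} 78 (2007), 10001.
\bibitem{BM} T. Bodineau and J. Martin, A universality property for last-passage percolation paths close to the axis, \emph{Electron. Commun. Probab.} 10 (2005), 105--112.
\bibitem{CH} I. Corwin and A. Hammond, Brownian Gibbs property for Airy line ensembles, \emph{Invent. Math.} 195 (2014), 441--508.
\bibitem{CQR} I. Corwin, J. Quastel and D. Remenik, Renormalization fixed point of the KPZ universality class, \emph{J. Stat. Phys.} 160 (2015), 815--834.
\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag, The directed landscape, \emph{Acta Math.} 229 (2022), 201--285.
\bibitem{DV1} D. Dauvergne and B. Vir\'ag, Bulk properties of the Airy line ensemble, \emph{Ann. Probab.} 49 (2021), 1738--1777.
\bibitem{DV2} D. Dauvergne and B. Vir\'ag, The scaling limit of the longest increasing subsequence, arXiv:2104.08210.
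\bibitem{DZ} D. Dauvergne and L. Zhang, Characterization of the directed landscape from the KPZ fixed point, arXiv:2412.13032.
\bibitem{J} K. Johansson, Shape fluctuations and random matrices, \emph{Comm. Math. Phys.} 209 (2000), 437--476.
\bibitem{LR} M. Ledoux and B. Rider, Small deviations for beta ensembles, \emph{Electron. J. Probab.} 15 (2010), 1319--1343.
\bibitem{MZ} S. McKeown and X. Zhang, Near-the-axis universality in last passage percolation, arXiv:2509.25059.
\bibitem{OY} N. O'Connell and M. Yor, Brownian analogues of Burke's theorem, \emph{Stochastic Process. Appl.} 96 (2001), 285--304.
\bibitem{SV} S. Sarkar and B. Vir\'ag, Brownian absolute continuity of the KPZ fixed point with arbitrary initial condition, \emph{Ann. Probab.} 49 (2021), 1718--1737.
\bibitem{Se} T. Sepp\"al\"ainen, Exact limiting shape for a simplified model of first-passage percolation on the plane, \emph{Ann. Probab.} 26 (1998), 1232--1250.
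\bibitem{Su} T. Suidan, A remark on a theorem of Chatterjee and last passage percolation, \emph{J. Phys. A} 39 (2006), 8977--8981.
\bibitem{TW} C. A. Tracy and H. Widom, Level-spacing distributions and the Airy kernel, \emph{Comm. Math. Phys.} 159 (1994), 151--174.
\end{thebibliography}

\end{document}
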